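# A short proof of the Scott, Dirac and Schwinger corrections for heavy molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of Ivrii's expansion of the ground state energy of a heavy atom, ion or molecule through order $Z^{5/3}$, with a power-saving remainder. The proof works with the Green's function at imaginary energy. It needs no earlier result on spectral asymptotics and no computer assistance.

## 1. Introduction

Let $V=\sum_{m\le M}Z_m|x-y_m|^{-1}$ with $Z_m>0$. Put $Z=\sum Z_m$ and $a=\min_{m\ne m'}|y_m-y_{m'}|$, with $a=\infty$ if $M=1$. Let $E_N$ be the bottom of the spectrum of
$$\sum_{j\le N}(-\Delta_j-V(x_j))+\sum_{i<j}|x_i-x_j|^{-1}\quad\text{on }\textstyle\bigwedge^NL^2(\mathbb R^3;\mathbb C^q).$$
Write $D(f)=\frac12\iint f(x)f(y)|x-y|^{-1}$. Let $E^{\rm TF}$ and $\rho$ be the minimum and the minimizer of
$$\tfrac35(6\pi^2/q)^{2/3}\int\rho^{5/3}-\int V\rho+D(\rho)\qquad\Big(\rho\ge0,\ \int\rho\le N\Big).$$

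**Theorem 1.** Fix $M$, $q$ and $c_0>0$. There are $C,\delta>0$ such that, if $c_0Z\le N\le Z/c_0$ and $a\ge Z^{-1/3}$, then
$$\Big|E_N-E^{\rm TF}-\frac q8\sum_mZ_m^2+\Big(1+\frac q9\Big)\frac34\Big(\frac6{\pi q}\Big)^{1/3}\int\rho^{4/3}\Big|\le CZ^{5/3}\big(Z^{-\delta}+(aZ^{1/3})^{-\delta}\big).$$
If $\Psi$ is a ground state, $D(\rho_\Psi-\rho)$ obeys the same bound.

The charges $Z_m$ need not be comparable. In the factor $1+q/9$, the $1$ gives Dirac's term and the $q/9$ gives Schwinger's.

**Previous results.** The leading term is due to Lieb and Simon [LS]. The Scott term is due to Hughes [Hu] and Siedentop and Weikard [SW] for atoms, and to Ivrii and Sigal [IS] for molecules. Solovej and Spitzer [SS] gave a simpler proof of it, which does not reach order $Z^{5/3}$.

Fefferman and Seco obtained the $Z^{5/3}$ term for neutral atoms in a series of long papers (see [FS1] and the review [FMS]). The series includes a 143-page computer-assisted proof that the classical flow is aperiodic [FS2]. Bach [Ba] and Graf and Solovej [GS] simplified the many-body part.

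Theorem 1 is the main theorem of Ivrii [I1]. The numerical coefficients printed there differ from the classical values, which are the ones stated above and derived below. His proof rests on [GS] and on the theory in his monograph [I2] of Coulomb singularities, rough coefficients and long-time propagation. I know of no other proof in this generality.

**What is new.** The contribution is the proof. Four short arguments replace that machinery.

1. An integration by parts shows that the diagonal Green's function is local, with the sharp error (§3).
2. Locality lets us pass to a potential obeying a virial inequality. A small complex dilation then makes the operator elliptic. This treats regular points and nuclei together (§4).
3. An identity for the perihelion precession gives quantitative aperiodicity by hand, for every degree of ionization (§5).
4. A commutator with a slowly rotating observable excludes clustering of eigenvalues (§6).

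No Fourier integral operators, propagation of singularities or WKB analysis are used. The many-body correlation estimate is proved in §8.

Several ideas are borrowed. Green's function proofs of sharp Weyl laws go back to Avakumović [Av] (see also [FSa]), and Lemma 3 is Pleijel's [Pl]. Truncated complex dilation comes from [JMP]. Multiscale analysis and comparison with hydrogen follow [IS]. Section 6 is in the spirit of Helton [He] and uses Morawetz's multiplier (cf. [PV]). The ball-by-ball strategy in §8 is that of [Ba, GS].

**Quoted results.** Besides basic real analysis and ODE and elliptic theory, we use the following. Put
$$f_0(s)=\frac{s_+^{3/2}}{6\pi^2},\qquad f_1(s)=-\frac{s_+^{5/2}}{15\pi^2}.$$

* **(F1)** [LS] One has $\rho=qf_0(\Phi)$, where $\Phi=V-\rho*|x|^{-1}-\mu$, $\mu\ge0$ and $0\le\Phi+\mu\le V$. Also $\int\rho=\min(N,Z)$, and $\mu=0$ if $N\ge Z$. Every $\mu\ge0$ occurs for some real $N>0$.
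* **(F2)** [LT] If $0\le\gamma\le1$, then $\operatorname{Tr}(-\Delta\gamma)\ge c\int\rho_\gamma^{5/3}$.
* **(F3)** [Li] If $0\le\gamma\le1$ and $\operatorname{Tr}\gamma=N$, then $E_N$ is at most the Hartree–Fock energy of $\gamma$.
* **(F4)** [Zw, Ch. 4] For symbols with bounded derivatives, $\operatorname{Op}a=a(x,hD)$ is bounded on $L^2$, and $\operatorname{Op}a\operatorname{Op}b$ has symbol $ab-ih\nabla_\xi a\cdot\nabla_xb+O(h^2)$. The remainder is a Schwartz function if one factor is. The bounds involve finitely many seminorms.
* **(F5)** [CCW] If $|f^{(k)}|\ge c$ on an interval, where $k\ge1$, then $|\{|f|\le\alpha\}|\le C_k(\alpha/c)^{1/k}$.

We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm, and $[\varepsilon]$ for any positive quantity bounded by $C\varepsilon^{-C}$. We fix a smooth nondecreasing function $\phi$ with $\phi=0$ on $(-\infty,\frac12]$ and $\phi=1$ on $[1,\infty)$.

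## 2. Scaling and the Thomas–Fermi potential

Put $h=Z^{-1/3}$. We may assume that $h$ is small, since for bounded $Z$ all terms in Theorem 1 are bounded. Measure lengths in units of $h$ and energies in units of $h^{-4}$. The Hamiltonian becomes
$$\mathcal H=\sum_j(-h^2\Delta_j-V(x_j))+h^3\sum_{i<j}|x_i-x_j|^{-1},$$
with charges $z_m=Z_m/Z$ at mutual distances at least $R=aZ^{1/3}\ge1$. From now on $V,\rho,\Phi,\mu,E^{\rm TF}$ refer to these charges and to the particle number $N/Z$.

Let $d(x)=\min_m|x-y_m|$. Away from the nuclei, $\Delta\Phi=\frac{2q}{3\pi}\Phi_+^{3/2}$. Since $c\le\int\rho\le C\int(V-\mu)_+^{3/2}$, we have $\mu\le C$. Together with $\rho\le CV^{3/2}$ and $\int\rho\le1$, this gives
$$|\Phi-V|\le C,\qquad|\nabla\Phi|\le C(1+d^{-2}).\tag{2.1}$$

On $B(x,d)$, with $d=d(x)$, compare $\Phi$ with the supersolution $Cd^4(d^2-|y-x|^2)^{-4}$. This gives $\Phi\le Cd^{-4}$. On $\{d\ge r\}$ the subharmonic function $\Phi+\mu$ is therefore at most $(\mu+Cr^{-4})\sum_mr/|x-y_m|$. Taking $r=d(x)/2M$ yields
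$$-\mu\le\Phi\le Cd^{-4}-\mu/2.\tag{2.2}$$

Let $\mathcal V(x)=(1+z_m/d)(1+d)^{-4}$, where $y_m$ is the nucleus nearest to $x$. Rescaled interior elliptic estimates and (2.1), (2.2) give the following.

* **(P1)** Either $\Phi\le0$ on $B(x,d/2)$, or $|\partial^\alpha\Phi|\le C\mathcal Vd^{-|\alpha|}$ on $B(x,d/4)$ for $|\alpha|\le2$.
* **(P2)** If $\Phi\asymp\zeta^2$ on $B(x,2\ell)$ and $4\ell\le d$, then $|\partial^\alpha\Phi|\le C_\alpha\zeta^2\ell^{-|\alpha|}$ on $B(x,\ell)$ for all $\alpha$.
* **(P3)** For $r=|x-y_m|\le cz_m$, we have $|\partial^\alpha(\Phi-z_m/r)|\le C_\alpha r^{-|\alpha|}$.

Let $\Phi_m$ be the radial Thomas–Fermi potential of the $m$-th nucleus alone, with the same $\mu$. The functions $\Phi_m-\Phi$ and $\Phi-\Phi_m-\sum_{l\ne m}z_l/|x-y_l|$ vanish at infinity and are subharmonic where they are positive. Hence:

* **(P4)** $0\le\Phi-\Phi_m\le2/R$ on $B(y_m,R/2)$.

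Let $H=-h^2\Delta-\Phi$ on $L^2(\mathbb R^3)$ and $P=1_{H<0}$. Let $e_0(x)$ and $e_1(x)$ be the diagonals of the kernels of $P$ and $HP$. Put $\chi_h=1-\prod_m\phi(h^2|x-y_m|)$. Sections 3–7 prove the following theorem, in which $h$ is a small parameter independent of $\Phi$.

**Theorem 2.** There is $\delta>0$ such that, with $\varepsilon_*=(h+R^{-1})^\delta$,
$$\operatorname{Tr}HP=h^{-3}\int f_1(\Phi)+\frac1{8h^2}\sum z_m^2-\frac q{72\pi^3h}\int\Phi_+^2+O(\varepsilon_*h^{-1}).$$
Moreover $w=\chi_h^2e_0-h^{-3}f_0(\Phi)$ satisfies $|\int w|+D(w)^{1/2}\le C\varepsilon_*h^{-2}$.

## 3. The diagonal Green's function

Let $K$ be a complex function with $|K|\le C(1+1/d)$, and suppose that $T=-h^2\Delta-K$ is invertible. Suppose $x$ is not a nucleus, and put $u_*=(1-h^2\Delta)^{-1}\delta_x$. Then
$$u=T^{-1}\delta_x=u_*+T^{-1}(K+1)u_*$$
lies in $L^2$, and the last term is continuous. Define
$$g[K](x)=\lim_{y\to x}\Big(u(y)-\frac1{4\pi h^2|y-x|}\Big).$$
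The resolvent identity reads
$$g[K](x)-g[\tilde K](x)=\int(K-\tilde K)\,u\tilde u.\tag{3.1}$$

In §§3–4, $\Phi$ is any real potential of this class. Write $g(\lambda)=g(x,\lambda)=g[\Phi+\lambda](x)$ and $u_\lambda=(H-\lambda)^{-1}\delta_x$. Let $\nu$ be the spectral measure of $\delta_x$. Then $e_j(x)=\int_{t<0}t^jd\nu$ and $g'(\lambda)=\int(t-\lambda)^{-2}d\nu$. Also
$$\operatorname{Im}g(i\eta)=\eta\|u_{i\eta}\|^2=\int\frac{\eta\,d\nu}{t^2+\eta^2}\le\max\Big(\frac\eta h,\frac h\eta\Big)\operatorname{Im}g(ih).\tag{3.2}$$

Let $-\Lambda$ lie below the spectrum. Let $\Gamma$ run from $-\Lambda$ along a quarter circle to $i\Lambda$, and then straight to $0$. By Hardy's inequality, $\|\Phi(\Lambda/2-h^2\Delta)^{-1}\|\le\frac12$ for $\Lambda=Ch^{-2}$. With this choice $\|u_{-\Lambda}\|\le C/h$, so
$$\|u_\lambda\|\le Ch^{-3}|\lambda|^{-1}\ \text{ on }\Gamma,\qquad e_0\le Ch^{-6}.\tag{3.3}$$

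For $\lambda\in\Gamma$, put $\lambda_\tau=i\tau$ if $|\lambda|\le\tau$ and $\lambda_\tau=\lambda$ otherwise. Define
$$e_j^\tau(x)=\frac1\pi\operatorname{Im}\int_\Gamma\lambda^jg(\lambda_\tau)\,d\lambda\qquad(j=0,1).$$
This does not depend on $\Lambda$, and is unchanged if a real constant is added to $g$.

**Lemma 3.** $|e_j-e_j^\tau|\le C\tau^{j+1}\operatorname{Im}g(i\tau)$.

*Proof.* It suffices to treat $g=(t-\lambda)^{-1}$. For $t\neq0$ we have $\frac1\pi\operatorname{Im}\int_\Gamma\lambda^jg\,d\lambda=t^j1_{t<0}$. Up to a factor $\pm1/\pi$, the errors for $j=0,1$ are
$$\int_0^\tau\Big(\frac t{t^2+\eta^2}-\frac t{t^2+\tau^2}\Big)d\eta,\qquad\int_0^\tau\Big(\frac{\eta^2}{t^2+\eta^2}-\frac{\eta\tau}{t^2+\tau^2}\Big)d\eta.$$
These are $O(\tau^{j+2}/(t^2+\tau^2))$. For $t=0$, let $t\downarrow0$. ∎

**Lemma 4 (locality).** Suppose $\Phi=\tilde\Phi$ on $B(0,2)$, and $\Phi\le C$ on $1\le|y|\le2$. Let $|x|\le1$, $h\le1$ and $\tau\ge h$. Then
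$$\operatorname{Im}g(ih)\le C\operatorname{Im}\tilde g(ih),\qquad|e_j-\tilde e_j|+\frac\tau h|e_j^\tau-\tilde e_j^\tau|\le Ch^{j+1}\operatorname{Im}\tilde g(ih).$$
The constants depend only on the upper bound for $\Phi$ in the shell.

*Proof.* Let $\chi$ be a cutoff supported in the shell, and let $u=u_\lambda$. Put $A=h\|\chi\nabla u\|$, $B=\|\chi u\|$ and $E=h\|u\nabla\chi\|$. Testing the equation with $\chi^2\bar u$ gives
$$\operatorname{Im}\lambda\,B^2\le2AE,\qquad A^2\le(C+\operatorname{Re}\lambda)B^2+2AE.\tag{3.4}$$

Let $\lambda=i\eta$ with $\eta\ge h$, and put $\kappa=h\sqrt{1+\eta}/\eta\le(2h/\eta)^{1/2}$. Then (3.4) gives $B\le C\kappa\|u\nabla\chi\|$ and $hA\le C\eta\kappa^2\|u\nabla\chi\|$. Iterate with nested cutoffs. On a middle shell, $u$ has norm at most $C_n\kappa^n\|u\|$, and $h^2\nabla u$ has norm at most $C\eta\|u\|$. The same holds for $\tilde u$.

Let $\chi_1$ fall from $1$ to $0$ across the middle shell. Green's formula gives
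$$g-\tilde g=h^2\int\nabla\chi_1\cdot(u\nabla\tilde u-\tilde u\nabla u).$$
Hence $|g-\tilde g|\le C_n\kappa^n(\operatorname{Im}g\operatorname{Im}\tilde g)^{1/2}$. At $\eta=h$ this implies the first claim. Then (3.2) gives
$$|g-\tilde g|(i\eta)\le C_n(h/\eta)^n\operatorname{Im}\tilde g(ih)\quad\text{for all }n.$$

On the arc of $\Gamma$, (3.4) gives $B\le C\Lambda^{-1/2}E$ for large $\Lambda$. So $g-\tilde g=O(\Lambda^{-n})$ there in the same way. Let $\Lambda\to\infty$ and integrate in $\eta$ to bound $e_j^\tau-\tilde e_j^\tau$. Lemma 3 with $\tau=h$ then bounds $e_j-\tilde e_j$. ∎

## 4. Complex dilation

A *model potential* is $\Phi=\Phi_0+U$, where $\operatorname{supp}U\subset B(0,3)$, $|U|+|x\cdot\nabla U|\le\frac1{10}$, and one of the following holds:

* **(S)** $\Phi_0=1$ and $|\partial^\alpha U|\le C_\alpha$;
* **(C)** $\Phi_0=1/|x|$ and $|\partial^\alpha U|\le C_\alpha|x|^{-|\alpha|}$.

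Put $\mathcal D=2+x\cdot\nabla$. Both types satisfy the virial inequality $\mathcal D\Phi\ge c\Phi>0$.

In case (S) our test function is $\psi=\delta_0$. In case (C) it is any $\psi\ge0$ supported in $r/4\le|x|\le r$ with $|\partial^\alpha\psi|\le C_\alpha r^{-|\alpha|}$, where $h^{7/4}\le r\le1$.

Define the usual resolvent symbols
$$b_{-1}=0,\qquad b_0=(\xi^2-K)^{-1},\qquad b_k=b_0\,(2i\xi\cdot\nabla b_{k-1}+\Delta b_{k-2}).$$
Put $g_0[K]=F(K)=i\sqrt K/4\pi$, and $g_k[K]=(2\pi)^{-3}\int b_k\,d\xi$ for $k\ge1$. For odd $k$, $g_k=0$ by parity. For even $k$, $g_k$ is $i$ times a real combination of terms
$$K^{(1-k)/2-l}\,\partial^{\alpha_1}K\cdots\partial^{\alpha_l}K,\qquad|\alpha_i|\ge1,\quad\textstyle\sum|\alpha_i|=k.\tag{4.1}$$
For example,
$$b_2=b_0^3\Delta K+2b_0^4(\nabla K)^2-4b_0^4(\xi\cdot\nabla)^2K-12b_0^5(\xi\cdot\nabla K)^2.$$
Using $\int\xi_i\xi_jb_0^{l+1}=\frac{\delta_{ij}}{2l}\int b_0^l$ and $F^{(l)}=l!\,(2\pi)^{-3}\int b_0^{l+1}$, we get
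$$g_2=\tfrac16F''\Delta K+\tfrac1{12}F'''(\nabla K)^2.$$

**Lemma 5.** Let $\Phi$ be a model potential and $\Lambda=Ch^{-2}$. For every $A$ and all large $n$,
$$\Big\langle\psi,\ g(\lambda)-\sum_{k<n}h^{k-3}g_k[\Phi+\lambda]\Big\rangle=O(h^A)\qquad(\lambda\in\Gamma,\ |\lambda|\ge h^2).$$

*Proof.* Put $\theta=h^{1/32}$. The exponents in the bounds $h^{-C}$ below do not depend on $n$.

*Step 1: deformation.* Let $\lambda=i\eta$ and $K=\Phi+i\eta$. For $0\le t\le\theta$ put
$$K_t=\sum_{l\le n}\frac{(it)^l}{l!}\mathcal D^lK,\qquad\psi_t=\sum_{l\le n}\frac{(it)^l}{l!}\mathcal D^l\psi.$$
The virial inequality gives
$$\operatorname{Im}K_t\ge c(\eta+t\Phi),\qquad|K_t|\asymp\eta+\Phi.\tag{4.2}$$
So $-h^2\Delta-K_t$ has an inverse of norm at most $C/\eta$. For $x\in\operatorname{supp}\psi$, the formula for $u$ in §3 gives $|g[K_t]|+\int(1+\Phi)|u|^2\le Ch^{-C}$.

The pairing $\langle\psi,g[K]\rangle$ is unchanged when $\psi$ and $K$ both undergo the real dilation $f\mapsto e^{2s}f(e^s\cdot)$. Its generator is $\mathcal D$. So the derivative of the pairing in the direction $(\mathcal D\psi,\mathcal DK)$ vanishes. This derivative is complex linear by (3.1).

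Now $(\partial_t\psi_t,\partial_tK_t)$ equals $i(\mathcal D\psi_t,\mathcal DK_t)$, up to terms carrying a factor $t^n$. Therefore
$$\langle\psi_\theta,g[K_\theta]\rangle=\langle\psi,g[K]\rangle+O(\theta^nh^{-C}).$$
By (4.1), each $g_k$ has the same dilation invariance, so the same formula holds for it. It therefore suffices to expand $g[K_\theta](x)$ pointwise.

*Step 2: the elliptic expansion.* Now write $K$ for $K_\theta$, or for $\Phi+\lambda$ if $\lambda$ is on the arc. Let $\zeta^2=\Phi(x)+|\lambda|$. Let $\ell=1$ in case (S) and $\ell=r/8$ in case (C). Then $h/\zeta\ell\le Ch^{1/8}$.

On $B(x,\ell)$ we have $|\xi^2-K|\ge c\theta(\xi^2+\zeta^2)$. This follows from (4.2), or on the arc from $\Lambda\gg\Phi$. By induction,
$$|\partial_y^\alpha\partial_\xi^\beta b_k|\le C\theta^{-1-2k-|\alpha|-|\beta|}\ell^{-k-|\alpha|}(|\xi|+\zeta)^{-2-k-|\beta|}.$$
Let $\chi$ be a cutoff to $B(x,\ell)$, and put
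$$v(y)=\chi(y)(2\pi h)^{-3}\int e^{i(y-x)\cdot\xi/h}\sum_{k<n}h^kb_k(y,\xi)\,d\xi.$$
The recursion gives $(-h^2\Delta-K)v=\delta_x+f$ with $\|f\|\le Ch^{n/16-C}$. Indeed, each order gains a factor $h/(\zeta\ell\theta^2)\le Ch^{1/16}$, and so does each integration by parts in $\xi$ on $\operatorname{supp}\nabla\chi$.

The regular part of $v$ at $x$ is $\sum h^{k-3}g_k[K](x)$. It differs from $g[K](x)$ by $\int uf$. ∎

Put $e_{j,k}=\frac1\pi\operatorname{Im}\int_\Gamma\lambda^jg_k[\Phi+\lambda]\,d\lambda$. Only the endpoint $0$ contributes, since the primitive is real at $-\Lambda$. Thus $e_{j,k}$ is $\Phi^{j+1}$ times a combination of the terms (4.1) with $K=\Phi$. In particular
$$e_{j,0}=f_j(\Phi),\qquad e_{j,2}=\tfrac16f_j''\Delta\Phi+\tfrac1{12}f_j'''|\nabla\Phi|^2.$$
Accordingly, define
$$e_0^{\rm sc}=h^{-3}f_0(\Phi),\qquad e_1^{\rm sc}=h^{-3}f_1(\Phi)+\frac1{12h}\Big(f_1''(\Phi)\Delta\Phi+\Delta\big(f_1'(\Phi)\big)\Big).$$
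Here $\Delta\Phi$ is taken away from the nuclei, and the last Laplacian is distributional.

For $h^2\le\tau\le1$, Lemma 5 gives
$$\langle\psi,\operatorname{Im}g(i\tau)\rangle\le Ch^{-3}\langle\psi,\Phi^{1/2}\rangle+Ch,\qquad\Big\langle\psi,e_j^\tau-\sum_{k<n}h^{k-3}e_{j,k}\Big\rangle=O(h^{-3}\tau^{j+2}).\tag{4.3}$$
Taking $\tau=h^2$ in Lemma 3, we obtain
$$\langle\psi,e_1-e_1^{\rm sc}\rangle=\sum_{4\le k<n}h^{k-3}\langle\psi,e_{1,k}\rangle+O(h).\tag{4.4}$$

We now return to general potentials.

**Corollary 6.**

(a) If $\Phi\le Ch^2\ell^{-2}$ on $B(x,\ell)$, then $|e_j(x)|\le Ch^{2j}\ell^{-3-2j}$.

(b) Suppose $\Phi(x)=\zeta^2$, $|\partial^\alpha\Phi|\le C_\alpha\zeta^2\ell^{-|\alpha|}$ on $B(x,\ell)$, and $\hbar=h/\zeta\ell\le1$. Then at $x$,
$$|e_j-h^{-3}f_j(\Phi)|\le C\zeta^{2j}\ell^{-3}\hbar^{j-2}.$$
If $\zeta=\ell=1$ and $Ch\le\tau\le1$, then also
$$\operatorname{Im}g(ih)\le Ch^{-3},\qquad|e_j^\tau-e_j^{\rm sc}|\le C(h^{j-1}\tau^{-1}+h^{-3}\tau^{j+2}).\tag{4.5}$$

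*Proof.* (a) Scale to $h=1$, $\ell=2$, and take $\tilde\Phi=\Phi1_{B(x,2)}\le C$. By the maximum principle, $0\le\tilde u_{-C-1}\le u_*$. So $\int(t+C+1)^{-2}d\tilde\nu$ is bounded, and hence so are $\tilde e_j$ and $\operatorname{Im}\tilde g(i)$. Apply Lemma 4.

(b) By (a) we may assume that $\hbar$ is small. Rescale lengths by $c\ell$ and energies by $\zeta^2$. Then $\Phi$ agrees on $B(x,2)$ with a model of type (S) centred at $x$. Apply (4.3) and Lemmas 3 and 4. ∎

**Proposition 7.** There is a constant $S$ with the following property. Suppose $\Phi$ agrees on $B(0,2)$ with a model of type (C). If $\psi=1-\phi(|x|/t)$ with $h^{1/2}\le t\le1$, then
$$\langle\psi,e_1-e_1^{\rm sc}\rangle=Sh^{-2}+O(th^{-1}+h^{-4/5}).$$

*Proof.* Split $\psi$ into $O(|\log h|)$ dyadic shells, to which (4.3) and (4.4) apply, and a core of radius $r_1\asymp h^{7/4}$. For the model, (4.3), (3.2) and (3.3) give
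$$\langle\psi,\operatorname{Im}g(ih)\rangle\le C(h^{-3}t^{5/2}+h^{-7}r_1^3).$$
By Lemma 4 we may therefore replace $\Phi$ by the model.

Next we replace the model by $1/|x|$. By (3.1) and (3.3), this changes $g(\lambda)$ by $O(h^{-6}|\lambda|^{-2})$. By Lemma 3 with $\tau=h$, it changes $e_1$ by $O(h^{-6}|\log h|)$. The integral of this over the core is $O(h^{-4/5})$. The core part of $\langle\psi,e_1^{\rm sc}\rangle$ changes by $O(h^{-3}r_1^{3/2})$, which is smaller. On a shell of radius $r$, the relative change of the potential is $O(r)$. So the $k$-th term of (4.4) changes by $O((h/\sqrt r)^{k-3})=O(h^{1/8})$.

For $\Phi=1/|x|$, scaling shows that the pairing has the form $h^{-2}S(t/h^2)$. Formula (4.4) for shells of unit radius says that $S(r)-S(r')=O(r^{-3/2})$ for $r/2\le r'\le r$. Hence $S(r)=S+O(r^{-3/2})$. ∎

## 5. Precession of Thomas–Fermi orbits

For $\sigma\ge0$ let $\omega(r)$ solve
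$$\omega_{rr}=\sigma r^{-1/2}\omega_+^{3/2},\qquad\omega(0)=1,\quad\omega_r(0)=-1.$$
Let $\mathcal S$ be the set of $\sigma$ for which $\omega$ is nonincreasing. It is closed, and it is bounded because $\omega\ge1-r$. Up to scaling, every atomic Thomas–Fermi potential is $\omega/r$ with $\sigma\in\mathcal S$.

Let $s=\log r$, and let primes denote $d/ds$. Where $\omega>0$, put $v=r\omega$, $p=2-v'/v$ and $w=\sigma r\sqrt v$. Then $p>1$, $p(-\infty)=1$, and
$$p'=p^2-p-w,\qquad w'=\tfrac12(4-p)w.\tag{5.1}$$
Put $J=v-L^2$. In one radial period, the zero-energy orbit with angular momentum $L$ turns through the angle
$$\Theta(L)=2L\int_{J>0}J^{-1/2}ds.$$

**Lemma 8.** For $\sigma\in\mathcal S$ we have $p'>0$. The function $v$ has a single critical point, which is a nondegenerate maximum $v_0$, and $v$ tends to $0$ at both ends. There are $c,C>0$ such that, for all nonzero $\sigma\in\mathcal S$, all real $t$ and all $\alpha>0$,
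$$|\{L\in(0,\sqrt{v_0}):|\Theta(L)-t|\le\alpha\}|\le C(\alpha/\sigma)^c.$$

*Proof. Step 1: the phase plane.* Put $Y=\frac14(p-1)(4-p)-p'$. By (5.1),
$$Y'=\tfrac14(8p-1)Y+\tfrac1{16}(p-1)(4-p).$$
Suppose $Y>0$ at a point where $p\le4$. Then $p$ can never cross $4$, and $Y$ grows exponentially. So $p'\to-\infty$, contradicting $p>1$. Hence
$$p'\ge\tfrac14(p-1)(4-p)\quad\text{where }p\le4.\tag{5.2}$$
There are two cases.

*Ion.* Suppose $p$ reaches $4$. There $p'>0$, since $(p,w)=(4,12)$ is an equilibrium. Afterwards $w$ is nonincreasing and $p'$ increases. So $p\to\infty$ at a finite $s$, where $v$ vanishes.

*Neutral atom.* Otherwise $(p,w)$ increases to $(4,12)$. This point is a saddle with eigenvalues $(7\pm\sqrt{73})/2$. So
$$4-p\sim c_*r^{-\gamma},\qquad c_*>0,\qquad\gamma=\tfrac12(\sqrt{73}-7)\in(\tfrac12,1).\tag{5.3}$$
In both cases the claims about $p$ and $v$ follow.

*Step 2: an identity.* Put $Q=p^2J+(p-2)^2L^2$. The number $2L^2-pv+2iL\sqrt J$ has squared modulus $vQ$. Its argument is the true anomaly of the osculating Kepler orbit, and runs from $0$ to $\pi$ between the turning points. By (5.1), the derivative of this argument is $L/\sqrt J-2wL\sqrt J/Q$. Therefore
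$$\Theta(L)=2\pi+4\sigma I(L),\qquad I(L)=\int_{J>0}r\sqrt v\,\frac{L\sqrt J}Q\,ds.$$

Write $v=v_0-u^2$ with $u$ increasing in $s$. Substitute $u=\varrho\sin\varphi$, where $\varrho^2=v_0-L^2$. Then
$$I(L)=L\int_{-\pi/2}^{\pi/2}\frac{r\sqrt v\,s_u\cos^2\varphi\,d\varphi}{p^2\cos^2\varphi+L^2\big(\frac{p-2}u\big)^2\sin^2\varphi},\qquad s_u=\frac{ds}{du}.$$
This is even in $\varrho$. So $I$ is analytic near $(0,\sqrt{v_0}]$, and its derivatives depend continuously on $\sigma\in\mathcal S$, including $\sigma=0$.

*Step 3: small $L$.* Fix $\sigma_0\in\mathcal S$. We claim that $dI/dL\ge c>0$ for $(\sigma,L)$ near $(\sigma_0,0)$.

Choose radii $r_1<r_2$ on opposite sides of the maximum of $v$. Substituting $v=L^2y$ turns the two parts of $I$ outside $[r_1,r_2]$ into
$$\int_1^{v(r_i)/L^2}f\,\frac{\sqrt{y-1}}{y-1+(1-2/p)^2}\,\frac{dy}y,\qquad f=\frac{r\sqrt v}{|p-2|\,p^2}.$$
We have
$$(\log f)'=\frac{4-p}2-\frac{3p-4}{p(p-2)}\,p'.$$
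This is positive for $p<2$, because $p'\le p(p-1)$. It is negative for $p\ge4$. It is also negative for $2<p<4$, by (5.2) and the inequality $(p-1)(3p-4)>2p(p-2)$.

So on both sides $f$ increases with $v$, while $(1-2/p)^2$ decreases. For fixed $y$, the integrands therefore increase with $L$. Thus $dI/dL$ is at least the derivative of the middle part plus the two terms coming from the upper limits. This lower bound is continuous in $(\sigma,L)$, and at $(\sigma_0,0)$ it equals
$$\int_{r_1}^{r_2}\frac{dr}{p^2}-\sum_{i=1,2}\frac{2r_i}{|p(r_i)-2|\,p(r_i)^2}.$$

Let $r_1\to0$. For an ion, the expression is positive when $r_2$ is near the edge, where $p\to\infty$. For the neutral atom, (5.3) shows that as $r_2\to\infty$ it is asymptotic to
$$\frac{c_*}{16}\Big(\frac1{2(1-\gamma)}-1\Big)r_2^{1-\gamma}>0.$$
This proves the claim.

*Step 4: conclusion.* By Step 3, $dI/dL\ge c$ on some interval $(0,L_0]$, so the analytic function $I$ is not constant. Hence $[L_0,\sqrt{v_0}]$ is covered by finitely many intervals, on each of which some derivative of $I$ of positive order stays away from $0$. This persists for $\sigma$ near $\sigma_0$. Apply (F5) and the compactness of $\mathcal S$. ∎

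## 6. Absence of clustering

Let $\Phi$ again be the Thomas–Fermi potential. For small $\varepsilon$ put
$$\mathcal G_\varepsilon=\{d\ge\varepsilon/2,\ \Phi\ge\varepsilon/2\}.$$
By (2.2), $d\le[\varepsilon]$ on this set. Call a function *$\varepsilon$-tame* if it and each of its derivatives are bounded by $[\varepsilon]$, with constants depending on the order. By (2.1) and (P2), $\Phi$ is $\varepsilon$-tame on $\mathcal G_\varepsilon$.

Throughout this section $h+R^{-1}$ is smaller than a sufficiently high power of the other small parameters. We cut off the kernel of each $\operatorname{Op}b$ smoothly to $|x-y|\le h^{1/2}$. This changes it by $O(h^\infty)$, and ensures that it sees $\Phi$ only where $\Phi$ is tame.

Let $\varepsilon h\le\eta\le h/\varepsilon$ and $G=(H-i\eta)^{-1}$. For operators $X$ and symbols $b$, put
$$\|X\|_G=h^2\|XG\|_2,\qquad\|b\|_\Sigma^2=\int_{\Phi>0}\int_{S^2}\big|b\big(x,\sqrt{\Phi(x)}\,n\big)\big|^2\,dn\,dx.$$
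By (3.2) and (4.5), rescaled, $\|1_{\mathcal G_{\varepsilon/4}}\|_G\le[\varepsilon]$.

**Lemma 9.** Let $\varepsilon'\le\varepsilon$, and let $b$ be an $\varepsilon'$-tame symbol supported over $\mathcal G_\varepsilon$. Then, with an absolute constant $c>0$,
$$\|\operatorname{Op}b\|_G\le[\varepsilon]\,\|b\|_\Sigma+[\varepsilon']h^c.$$

*Proof.* Let $t$ be a small fixed power of $h$. Split $b=b^{\rm off}+b^{\rm on}$, where $b^{\rm off}=b\,\phi(|\xi^2-\Phi|/t)$.

Put $\tilde b=b^{\rm off}/(\xi^2-\Phi)$. By (F4), $\operatorname{Op}b^{\rm off}=(\operatorname{Op}\tilde b)H+O([\varepsilon']t^{-C}h)$. Also $\|\operatorname{Op}\tilde b\|_2\le[\varepsilon']t^{-1}h^{-3/2}$ and $\|HG\|\le1$. So $\|\operatorname{Op}b^{\rm off}\|_G\le[\varepsilon']t^{-C}h^{1/2}$.

For $b^{\rm on}$, let $\|f\|=1$ and $v=\chi Gf$. Here $\chi$ is $\varepsilon$-tame, equals $1$ on $\mathcal G_{\varepsilon/2}$, and is supported in $\mathcal G_{\varepsilon/4}$. The local energy estimate gives $\|v\|+\|h\nabla v\|\le[\varepsilon]/h$ and $\|Hv\|\le[\varepsilon]$.

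Fix $x$, and put $r=h/t$ and $m(y)=(r^2+|y-x|^2)^{1/2}$. Integration by parts gives Morawetz's identity
$$\operatorname{Re}\langle2\nabla m\cdot\nabla v+v\Delta m,Hv\rangle=\int\Big(2h^2\nabla^2m(\nabla v,\nabla\bar v)-\tfrac12h^2(\Delta^2m)|v|^2+(\nabla m\cdot\nabla\Phi)|v|^2\Big).$$
Here $\nabla^2m\ge r^2m^{-3}$, $\Delta^2m\le0$, $|\nabla m|\le1$ and $0\le\Delta m\le3/m$. With Hardy's inequality we get
$$\|(r/m)^2h\nabla v\|^2\le[\varepsilon]rh^{-2}.$$

Write $b^{\rm on}=b'\cdot\xi$ with $b'=b^{\rm on}\xi/|\xi|^2$. By Cauchy–Schwarz and Plancherel,
$$|b^{\rm on}(x,hD)v(x)|^2\le[\varepsilon]h^{-4}\,t^{-1}\int|(1-t^2\Delta_\xi)b'(x,\xi)|^2d\xi.$$
The integrand is supported in $|\xi^2-\Phi|\le t$, and there $|(1-t^2\Delta_\xi)b'|\le[\varepsilon]|b|+[\varepsilon']t$. Take the supremum over $f$ and integrate in $x$. ∎

**Proposition 10.** Let $\psi$ be $\varepsilon$-tame and supported in $\mathcal G_\varepsilon$. For every $A$ there is $A'$, depending also on the tameness constants, such that $h+R^{-1}\le\varepsilon^{A'}$ implies:

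(a) $\big|\int\psi\,g'(x,i\eta)\,dx\big|\le C\varepsilon^Ah^{-4}$ for $\varepsilon h\le\eta\le h/\varepsilon$;

(b) $|\langle\psi,e_j-e_j^{\rm sc}\rangle|\le C\varepsilon^Ah^{j-2}$ for $j=0,1$.

*Proof of (a).* The integral equals $\operatorname{Tr}G\psi G$. We use parameters
$$\varepsilon\gg\varepsilon_1\gg\varepsilon_2\gg\varepsilon_3\gg\varepsilon^{A'},$$
each a sufficiently high fixed power of the preceding one. Call a quantity *negligible* if it is at most $[\varepsilon_3](h+R^{-1})^c$ for a fixed $c>0$.

By (P4), $\mathcal G_\varepsilon$ splits into pieces around nuclei with $z_m\ge c\varepsilon^2$. We treat one piece, and take $y_m=0$. The function $r\Phi_m$ is convex and bounded above, hence nonincreasing. So
$$\Phi_m=z_m\omega(\kappa r)/r,\qquad\kappa z_m\le C,\qquad\sigma=\tfrac{2q}{3\pi}z_m^{1/2}\kappa^{-3/2}\in\mathcal S.$$
Thus $\kappa^{\pm1}$ and $1/\sigma$ are at most $[\varepsilon]$. Lemma 8 applies to $v=r^2\Phi_m$, with the bound $[\varepsilon]\alpha^c$.

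The set $\{v\ge\varepsilon_1^2\}$ lies in $\mathcal G_{c\varepsilon_1^4}$. On it, the change of variable $s\leftrightarrow u$ of §5 is $\varepsilon_1$-tame in both directions. Indeed, the maximum of $v$ is uniformly nondegenerate for $\sigma\in\mathcal S$, and $|v'|\ge cv$ away from it. On the same set, $|\nabla(\Phi-\Phi_m)|\le[\varepsilon_1]R^{-1/2}$ by (P4) and interpolation.

*Step 1: resonances.* Take an $\varepsilon_3$-tame partition of unity $\sum\chi_l^2=1$ in the variable $\vec L=x\times\xi$, with supports of diameter $\varepsilon_3^2$. Put $L=|\vec L|$. Call $l$ *good* if, throughout $\operatorname{supp}\chi_l$,
$$\varepsilon_1\le L\le\sqrt{v_0}-\varepsilon_1,\qquad|n\Theta(L)-2\pi k|\ge\varepsilon_3\quad(1\le n\le1/\varepsilon_2,\ k\in\mathbb Z).$$
In this range of $L$, the function $n\Theta$ varies by less than $\varepsilon_3$ on each support. By Lemma 8, the values $L\le\sqrt{v_0}$ met by the other supports have measure at most $4\varepsilon_1+[\varepsilon_2]\varepsilon_3^c\le5\varepsilon_1$.

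For each good $l$, Dirichlet's approximation theorem gives $n\le1/\varepsilon_2$ and $k$ such that
$$\varepsilon_3\le|n\Theta-2\pi k|\le C\varepsilon_2\quad\text{on }\operatorname{supp}\chi_l.$$
This quantity is constant there up to a factor $2$.

*Step 2: slowly rotating observables.* On the surface $\xi^2=\Phi_m$ we have $(x\cdot\xi)^2+u^2=\varrho^2$. Define $\varphi$ by $u=\varrho\sin\varphi$ and $x\cdot\xi=\varrho\cos\varphi$. For good $l$, fix a unit vector orthogonal to some point of $\operatorname{supp}\chi_l$. Let $\vartheta$ be the polar angle of $x$ in the orbital plane, measured from the projection of this vector.

Along the Hamiltonian flow of $\xi^2-\Phi_m$, we have $\dot\varphi=2/(r^2s_u)$ and $\dot\vartheta=2L/r^2$. So
$$\Theta=L\int_0^{2\pi}s_u\,d\varphi,\qquad\text{and the radial period is}\quad T=\frac12\int_0^{2\pi}r^2s_u\,d\varphi.$$
Put $\beta_l=(n\Theta-2\pi k)/T$ and
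$$a_l=\chi_l(\vec L)\exp i\Big(n\vartheta+\int_0^\varphi\big(\tfrac12\beta_lr^2-nL\big)s_u\,d\varphi\Big).$$
The integral changes by $-2\pi k$ over a period, so $a_l$ is single-valued. It is $\varepsilon_3$-tame, and
$$\dot a_l=i\beta_la_l,\qquad\dot\beta_l=0.$$
Extend $a_l$ and $\beta_l$ off the surface to be constant along rays in $\xi$. Multiply $a_l$ by a cutoff to $\xi^2\asymp\Phi_m$.

*Step 3: the commutator.* Let $A_l,B_l,C_l,D_l$ be the quantizations of $a_l$, $\psi\bar a_l/\beta_l$, $\beta_la_l$ and $\beta_l^2a_l$. By (F4), (P4) and Lemma 9,
$$[H,A_l]=h(C_l+E_l),\qquad[H,C_l]=h(D_l+E_l'),$$
where $\|E_l\|_G$ and $\|E_l'\|_G$ are negligible. Since $[X,G]=G[H,X]G$,
$$\operatorname{Tr}B_lC_lG^2=h^{-1}\operatorname{Tr}[B_l,A_l]G-\operatorname{Tr}B_lGE_lG+h\operatorname{Tr}B_lG(D_l+E_l')G^2.$$

Multiply by $h^4$. The first term becomes negligible, because $\|[B_l,A_l]\|_2\le[\varepsilon_3]h^{-1/2}$. So do the terms with $E_l$ and $E_l'$. By Lemma 9, the remaining term is bounded, up to negligible errors, by
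$$[\varepsilon_1]\,\|a_l/\beta_l\|_\Sigma\,\|\beta_l^2a_l\|_\Sigma\le[\varepsilon_1]\,\varepsilon_2\,\|a_l\|_\Sigma^2.$$
There are $[\varepsilon_3]$ good indices, and $\sum|a_l|^2\le1$. Hence $h^4\big|\sum_l\operatorname{Tr}B_lC_lG^2\big|\le C\varepsilon^A$.

It remains to treat $X=\psi-\sum B_lC_l$, whose principal symbol is $\psi(1-\sum|a_l|^2)$. At a point of $\mathcal G_\varepsilon$, a set of values of $L$ of measure $5\varepsilon_1$ corresponds to a set of directions of measure at most $[\varepsilon]\varepsilon_1^{1/2}$. So Lemma 9 gives, up to a negligible error,
$$h^4|\operatorname{Tr}GXG|\le[\varepsilon]\,\|X\|_G\le[\varepsilon]\varepsilon_1^{1/4}\le C\varepsilon^A.$$

*Proof of (b).* Let $\varepsilon'$ be a high power of $\varepsilon$. Put $\tau=\varepsilon'h$ and $\tau'=h/\varepsilon'$. We use (a) with $\varepsilon'$ in place of $\varepsilon$ and with $A=4$.

By (4.5), $|e_j^{\tau'}-e_j^{\rm sc}|\le[\varepsilon]\varepsilon'h^{j-2}$ on $\mathcal G_\varepsilon$. By (a),
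$$|\langle\psi,e_j^\tau-e_j^{\tau'}\rangle|\le C\tau'^{\,j+2}\varepsilon'^4h^{-4}\le C\varepsilon'h^{j-2}.$$
Finally, apply (a) to a tame majorant $\tilde\psi$ of $|\psi|$, and integrate from $\eta=h$ to $\eta=\tau$. This gives $\langle\tilde\psi,\operatorname{Im}g(i\tau)\rangle\le[\varepsilon]h^{-3}$. So Lemma 3 gives $|\langle\psi,e_j-e_j^\tau\rangle|\le[\varepsilon]\varepsilon'h^{j-2}$. ∎

## 7. Proof of Theorem 2

A *cell* is a ball $Q=B(x_0,d/8)$, where $d$ and $\mathcal V$ are evaluated at $x_0$. Put $\hbar=h/(d\sqrt{\mathcal V})$. Let $Q_t=Q\cap\{\Phi\le t\mathcal V\}$ for $0<t<1$, and let $Q_1=Q$.

**Lemma 11.** For $0<t\le1$ and $1\le s\le2$,
$$\|e_1-e_1^{\rm sc}\|_{L^1(Q_t)}\le C\mathcal V\,(t^{1/2}\hbar^{-1}+\hbar^{-3/4}+\hbar^2),$$
$$\|e_0-e_0^{\rm sc}\|_{L^s(Q_t)}\le Cd^{3/s-3}(t^{1/2}\hbar^{-2}+\hbar^{-7/4}+1).$$

*Proof.* Scale to $d=\mathcal V=1$, so that $h=\hbar$. In the first case of (P1), use Corollary 6(a). Otherwise $\Phi$ is bounded in $C^2$ near $Q$.

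Test $\Delta\Phi$ against a cutoff times the truncation of $\Phi$ at $\pm t$. This gives the first bound below, and dyadic summation gives the second:
$$\int_{Q\cap\{|\Phi|\le t\}}|\nabla\Phi|^2\le Ct,\qquad\int_{Q\cap\{0<|\Phi|\le t\}}\frac{|\nabla\Phi|^2}{|\Phi|^{1/2}}\le Ct^{1/2}.\tag{7.1}$$
So the term of order $1/h$ in $e_1^{\rm sc}$ is an integrable function and obeys the claimed bound. By Corollary 6(a), we may now assume that $h$ is small. We may also assume $t\ge h^{1/2}$.

Where $\Phi\le-t$, use Corollary 6(a) with $\ell=ct$. At any other point put $m=|\Phi|+h$ and $\gamma=|\nabla\Phi|+m^{1/2}$. We claim that
$$|e_0-h^{-3}f_0(\Phi)|\le Ch^{-2}\gamma,\qquad|e_1-h^{-3}f_1(\Phi)|\le Ch^{-1}\gamma^2m^{-1/2}.$$

If $m^{3/2}\ge Ch\gamma$, take $\ell=cm/\gamma$. Then $|\Phi|\asymp m$ on $B(x,2\ell)$. Apply Corollary 6(b) with (P2) if $\Phi>0$, and Corollary 6(a) if $\Phi<0$.

Otherwise take $\ell=(h^2/\gamma)^{1/3}$. Then $|\Phi|\le Ch^2\ell^{-2}$ on $B(x,\ell)$, and Corollary 6(a) applies. This proves the claim. Integrate it using (7.1). ∎

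Let $\varepsilon=\min(\varepsilon_0,(h+R^{-1})^{1/A'})$, with $\varepsilon_0$ small and $A'$ large. Let $c_1$ be a small constant. Put $r_m=\min(\varepsilon,c_1z_m)$ if $z_m\ge h^{3/4}$, and $r_m=h^{3/4}$ otherwise. Define
$$\psi_m=1-\phi\Big(\frac{|x-y_m|}{r_m}\Big),\qquad\psi_g=\phi\Big(\frac\Phi\varepsilon\Big)\prod_m\phi\Big(\frac{|x-y_m|}\varepsilon\Big),\qquad\psi_o=1-\psi_g-\sum_m\psi_m.$$
Cover the complement of the nuclei by cells, with boundedly many cells for each dyadic value of $d$. We pair $e_1-e_1^{\rm sc}$ with each of these functions.

*Nuclei with $z_m\ge h^{3/4}$.* Rescale lengths by $c_1z_m$. By (P3), Proposition 7 applies, with semiclassical parameter $h/(\sqrt{c_1}z_m)$. So $\psi_m$ contributes $Sz_m^2h^{-2}+O(\varepsilon h^{-1}+h^{-4/5})$.

*The other nuclei.* For any real cutoff $\chi$,
$$\operatorname{Tr}H\chi P\chi=\int\chi^2e_1+h^2\int|\nabla\chi|^2e_0.\tag{7.2}$$
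Take $\chi=1-\phi(|x-y_m|/2r_m)$. By (F2), the left side is at least $-Ch^{-3}\int_{\operatorname{supp}\chi}\Phi_+^{5/2}\ge-Ch^{-3/4}$. The last term is $O(h^{-1/4})$ by Lemma 11. Since $e_1\le0$, we get $\langle\psi_m,e_1\rangle=O(h^{-3/4})$. The same bound holds for $\langle\psi_m,e_1^{\rm sc}\rangle$ and for $z_m^2h^{-2}$. So the previous formula for the contribution of $\psi_m$ still holds.

*The function $\psi_o$.* It vanishes for $|x-y_m|\le c\max(z_m,h^{3/4})$, so $\mathcal V\asymp(1+d)^{-4}$ on its support. The support lies in $\{d\le\varepsilon\}\cup\{\Phi\le\varepsilon\}$. Use Lemma 11 with $t=1$ on the first set, and with $t=\min(1,\varepsilon/\mathcal V)$ on the second. The sum over cells is $O(\varepsilon^{1/2}h^{-1}+h^{-3/4})$.

*The function $\psi_g$.* It contributes $O(\varepsilon h^{-1})$. This follows from Proposition 10 if $\varepsilon<\varepsilon_0$, and from Lemma 11 if $\varepsilon=\varepsilon_0$.

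Add these contributions. The term $\Delta(f_1'(\Phi))$ integrates to zero by (2.2), so
$$\operatorname{Tr}HP=h^{-3}\int f_1(\Phi)+\frac S{h^2}\sum z_m^2+\frac1{12h}\int f_1''(\Phi)\Delta\Phi+O(\varepsilon^{1/2}h^{-1}).$$
By the Thomas–Fermi equation, $\frac1{12}f_1''(\Phi)\Delta\Phi=-\frac q{72\pi^3}\Phi_+^2$.

To find $S$, note that with $\varepsilon=\varepsilon_0$ the argument does not use §§5–6. It therefore applies to $\Phi=1/|x|-1$, which satisfies (2.1), (2.2) and (P1)–(P3). For $h=1/2k$ with $k$ an integer, the hydrogen spectrum gives
$$\operatorname{Tr}HP=-\sum_{n=1}^k(k^2-n^2)=-\frac1{12h^3}+\frac1{8h^2}+O(h^{-1}).$$
Thus $S=\frac18$.

It remains to estimate $w$. On $\{d\le h^2\}$ use (3.3), and on $\{d\ge h^{-2}\}$ use (2.2). In between, use Lemma 11 with the same choices of $t$ as above, noting that $\mathcal V\le Cd^{-1}(1+d)^{-3}$. This gives
$$\|(1-\psi_g)w\|_{L^1\cap L^{6/5}}\le C\varepsilon^{1/4}h^{-2}.$$
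By the Hardy–Littlewood–Sobolev inequality, this controls both the integral and $D^{1/2}$ of this part. If $\varepsilon=\varepsilon_0$, the same argument handles all of $w$.

Otherwise, write $D(\psi_gw)=c\int|\widehat{\psi_gw}(k)|^2|k|^{-2}dk$. Lemma 11 gives $\|\psi_gw\|_{L^2}\le[\varepsilon]h^{-2}$. So for a large fixed $B$, the frequencies $|k|\ge\varepsilon^{-B}$ contribute at most $C\varepsilon h^{-4}$. For $|k|\le\varepsilon^{-B}$, the function $\psi_ge^{-ik\cdot x}$ is $\varepsilon$-tame. Proposition 10 then gives $|\widehat{\psi_gw}(k)|\le C\varepsilon^Bh^{-2}$, in particular at $k=0$. Theorem 2 follows with $\delta=1/(4A')$. ∎

## 8. The many-body problem

From now on $H$ and $P$ include spin, so their traces and densities gain a factor $q$. Let $\Psi$ be a normalized state with one-body density matrix $\gamma$. Then
$$\langle\mathcal H\rangle_\Psi=\operatorname{Tr}H\gamma-\mu N-h^{-3}D(\rho)+h^3D(\rho_\gamma-h^{-3}\rho)+h^3I_\Psi,\tag{8.1}$$
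where $I_\Psi=\langle\sum_{i<j}|x_i-x_j|^{-1}\rangle_\Psi-D(\rho_\gamma)$. The Hartree–Fock energy of $\gamma$ is the same expression with $I_\Psi$ replaced by
$$I_\gamma=-\frac12\iint\frac{|\gamma(x,y)|^2}{|x-y|}.$$

We use the formula of Fefferman and de la Llave [FL]:
$$\frac1{2|x-y|}=\int1_B(x)1_B(y)\,dB,\qquad B=B(z,r),\quad dB=\frac{dz\,dr}{2\pi r^5}.$$
Let $X=1_B$, $\mathcal N=\sum_jX(x_j)$ and $\bar n=\operatorname{Tr}X\gamma$. Then $I_\Psi$ and $I_\gamma$ are the $dB$-integrals of
$$I_\Psi(B)=\operatorname{Var}\mathcal N-\bar n,\qquad I_\gamma(B)=-\|X\gamma X\|_2^2.$$
Both are at least $-\min(\bar n,\bar n^2)$.

**Lemma 12.** Let $\Pi$ be an orthogonal projection and $p=\operatorname{Tr}X\Pi<\infty$. Suppose that
$$\theta:=\|\gamma^{1/2}(1-\Pi)X\|_2+\|(1-\gamma)^{1/2}\Pi X\|_2\le1.$$
Then $|I_\gamma(B)-I_\Pi(B)|\le C(1+p)\theta$ and $I_\Psi(B)\ge I_\Pi(B)-C(1+p)\theta$.

*Proof.* Since $\gamma-\Pi=\gamma(1-\Pi)-(1-\gamma)\Pi$, we have $\|(\gamma-\Pi)X\|_2\le\theta$. This gives the first claim.

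Let $y=(1-\Pi)X\Pi$, and let $Y$ be its second quantization. Put $v=\|y\|_2^2=p+I_\Pi(B)$. For an orthonormal basis $(\varphi_k)$ of the range of $X$,
$$Y^*=\sum_ka^*(\Pi\varphi_k)\,a((1-\Pi)\varphi_k).$$
By Cauchy–Schwarz, $\|Y^*\Psi\|\le\sqrt p\,\theta$. Also $\|Y\Psi\|^2=\|Y^*\Psi\|^2+\operatorname{Tr}\gamma[y^*,y]\le p\theta^2+v$. Expanding $\|(\mathcal N-\bar n-Y+Y^*)\Psi\|^2\ge0$ gives
$$\operatorname{Var}\mathcal N\ge\operatorname{Tr}\gamma[X,y-y^*]-(\sqrt v+2\sqrt p\,\theta)^2.$$
With $\Pi$ in place of $\gamma$, the trace equals $2v$. This replacement costs at most $4\sqrt p\,\theta$. Finally, $\bar n\le(\sqrt p+\theta)^2$. ∎

Suppose that $\operatorname{Tr}\gamma$ and $\operatorname{Tr}H\gamma$ are at most $Ch^{-3}$. Since $\Phi_+$ is bounded in $L^{5/2}$, (F2) gives $\int\rho_\gamma^{5/3}\le Ch^{-5}$. Put $n_B=\bar n+|B|h^{-3}\rho(z)$. Then
$$\int n_B\,dz\le C(r/h)^3,\qquad\int n_B^{5/3}dz\le C(r/h)^5.\tag{8.2}$$
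Use the first bound for $r\ge h$ and the second for $r\le h$. This gives $I_\Psi\ge-Ch^{-4}$.

**Proposition 13.** Suppose $0\le\gamma\le1$, $\operatorname{Tr}\gamma\le Ch^{-3}$ and $\operatorname{Tr}H\gamma\le\operatorname{Tr}HP+Ch^{-1}$. Put $I_0=-\frac q{8\pi^3h^4}\int\Phi_+^2$. Then $|I_\gamma-I_0|\le Ch^{c-4}$. If $\gamma$ comes from a state $\Psi$, then $I_\Psi\ge I_0-Ch^{c-4}$.

*Proof.* For a ball centred at $z$, take the free Fermi projection $\Pi=1_{-h^2\Delta<\Phi(z)}$. Then $p=|B|h^{-3}\rho(z)$. Dirac's integral $\iint_{|k|,|k'|\le1}|k-k'|^{-2}=4\pi^2$ gives $\int I_\Pi(B)\,dB=I_0$.

Let $\varepsilon$ be a small fixed power of $h$, and let $\tau=h^{1/2}$. Consider a ball with $\varepsilon h\le r\le h/\varepsilon$ and $d(z)\ge\varepsilon^2$, and a point $x\in B$. The Green's function $u^0_{i\eta}$ of the constant potential $\Phi(z)$ has modulus
$$\frac{e^{-\kappa|y-x|}}{4\pi h^2|y-x|},\qquad\kappa^{-1}\le[\varepsilon]\,h\max(\eta^{-1},\eta^{-1/2}).$$
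By (2.1), for $\eta\ge\tau$,
$$\|u_{i\eta}-u^0_{i\eta}\|\le\eta^{-1}\|(\Phi-\Phi(z))u^0_{i\eta}\|\le[\varepsilon]\,\eta^{-1}(h+\kappa^{-1})\,h^{-2}\kappa^{-1/2}.$$
Now use
$$1_{t<0}=\frac12-\frac1\pi\int_\tau^\infty\operatorname{Re}\frac1{t-i\eta}\,d\eta+O\Big(\frac\tau{|t-i\tau|}\Big).$$
It gives
$$\|(P-\Pi)\delta_x\|+\|1_{|H|\le\tau}\delta_x\|\le C\tau(\|u_{i\tau}\|+\|u^0_{i\tau}\|)+\int_\tau^\infty\|u_{i\eta}-u^0_{i\eta}\|\,d\eta\le[\varepsilon]h^{-5/4}.$$
The energy hypothesis gives
$$\|\gamma^{1/2}1_{H>\tau}\|_2^2+\|(1-\gamma)^{1/2}1_{H<-\tau}\|_2^2\le\tau^{-1}\operatorname{Tr}H(\gamma-P)\le Ch^{-3/2}.$$
Hence $\theta^2\le[\varepsilon]h^{1/2}+\int_Bf$, for a fixed function $f\ge0$ with $\int f\le Ch^{-3/2}$. So for each such $r$, the centres with $\theta>h^{1/8}$ or $d(z)<\varepsilon^2$ form a set of measure $O(\varepsilon^6)$.

Discard the balls with these centres, the balls with $r\notin[\varepsilon h,h/\varepsilon]$, and the balls with $n_B\le\varepsilon^2$. By (8.2) and Hölder's inequality, the integral of $\min(n_B,n_B^2)$ over all discarded balls is $O(\varepsilon h^{-4})$.

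The remaining balls have total $dB$-measure at most $[\varepsilon]h^{-4}$, again by (8.2). On each of them Lemma 12 gives an error at most $[\varepsilon]h^{1/8}$. ∎

**Proof of Theorem 1.** Put
$$E_*=\operatorname{Tr}HP-\mu N-h^{-3}D(\rho)+h^3I_0.$$
By (F1),
$$E^{\rm TF}=q\int f_1(\Phi)-\mu N/Z-D(\rho),\qquad\frac q{8\pi^3}\int\Phi_+^2=\frac34\Big(\frac6{\pi q}\Big)^{1/3}\int\rho^{4/3}.$$
In view of Theorem 2, it suffices to prove $\inf\operatorname{spec}\mathcal H=E_*+O(\varepsilon_*h^{-1})$. We decrease $\delta$ so that the error $h^c$ of Proposition 13 is at most $\varepsilon_*$.

*Upper bound.* Electrons can be sent to infinity, so it is enough to find a trial matrix of trace $N'=\min(N,\lfloor Z\rfloor)$. Note that $\mu N'=\mu N$ and $N'=h^{-3}\int\rho+O(1)$.

Let $H_t$ and $P_t$ correspond to the parameter $h_t=h\sqrt{1+t}$, with the same $\Phi$. Put $\gamma_t=\chi_{h_t}P_t\chi_{h_t}$. By (7.2) and Corollary 6(a), $\operatorname{Tr}H_t\gamma_t=\operatorname{Tr}H_tP_t+O(1)$.

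Take $t=\pm C_1h\varepsilon_*$ with $C_1$ large. By Theorem 2, the traces of the two matrices $\gamma_t$ lie on opposite sides of $N'$. So some convex combination $\gamma$ of them has trace $N'$. Theorem 2 also gives $D(\rho_\gamma-h^{-3}\rho)\le C\varepsilon_*^2h^{-4}$.

Since $H=2H_t-H_{2t}$, Theorem 2 yields
$$\operatorname{Tr}H\gamma_t\le2\operatorname{Tr}H_tP_t-\operatorname{Tr}H_{2t}P_{2t}+C\le\operatorname{Tr}HP+C(t^2h^{-3}+\varepsilon_*h^{-1}).$$
Now (F3), (8.1) and Proposition 13 give $\inf\operatorname{spec}\mathcal H\le E_*+C\varepsilon_*h^{-1}$.

*Lower bound.* Let $\Psi$ have energy within $1$ of the infimum. By (2.1), $\operatorname{Tr}H\gamma\le Ch^{-3}$, so $I_\Psi\ge-Ch^{-4}$. The upper bound and (8.1) then give $\operatorname{Tr}H\gamma\le\operatorname{Tr}HP+Ch^{-1}$. Proposition 13 applies, and (8.1) yields
$$\langle\mathcal H\rangle_\Psi\ge E_*+h^3D(\rho_\gamma-h^{-3}\rho)-C\varepsilon_*h^{-1}.$$
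Together with the upper bound, this proves both assertions. ∎

## References

[Av] V. G. Avakumović, Math. Z. 65 (1956), 327–344.

[Ba] V. Bach, Commun. Math. Phys. 147 (1992), 527–548; 155 (1993), 295–310.

[CCW] A. Carbery, M. Christ, J. Wright, J. Amer. Math. Soc. 12 (1999), 981–1015.

[FL] C. Fefferman, R. de la Llave, Rev. Mat. Iberoam. 2 (1986), 119–213.

[FMS] R. L. Frank, K. Merz, H. Siedentop, *The Scott conjecture for large Coulomb systems: a review*, arXiv:2204.10081.

[FS1] C. Fefferman, L. Seco, *On the Dirac and Schwinger corrections to the ground-state energy of an atom*, Adv. Math. 107 (1994).

[FS2] C. Fefferman, L. Seco, *Aperiodicity of the Hamiltonian flow in the Thomas–Fermi potential*, Rev. Mat. Iberoam. 9 (1993), 409–551.

[FSa] R. L. Frank, J. Sabin, *Sharp Weyl laws with singular potentials*, arXiv:2007.04284.

[GS] G. M. Graf, J. P. Solovej, Rev. Math. Phys. 6 (1994), 977–997.

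[He] J. W. Helton, Indiana Univ. Math. J. 26 (1977), 997–1018.

[Hu] W. Hughes, Adv. Math. 79 (1990), 213–270.

[I1] V. Ivrii, *Asymptotics of the ground state energy of heavy molecules and related topics*, arXiv:1210.1132.

[I2] V. Ivrii, *Microlocal Analysis, Sharp Spectral Asymptotics and Applications*, I–V, Springer, 2019.

[IS] V. Ivrii, I. M. Sigal, Ann. of Math. 138 (1993), 243–335.

[JMP] A. Jensen, É. Mourre, P. Perry, Ann. Inst. H. Poincaré Phys. Théor. 41 (1984), 207–225.

[Li] E. H. Lieb, Phys. Rev. Lett. 46 (1981), 457–459.

[LS] E. H. Lieb, B. Simon, Adv. Math. 23 (1977), 22–116.

[LT] E. H. Lieb, W. Thirring, Phys. Rev. Lett. 35 (1975), 687–689.

[Pl] Å. Pleijel, Israel J. Math. 1 (1963), 166–168.

[PV] B. Perthame, L. Vega, J. Funct. Anal. 164 (1999), 340–355.

[SS] J. P. Solovej, W. L. Spitzer, Commun. Math. Phys. 241 (2003), 383–420.

[SW] H. Siedentop, R. Weikard, Commun. Math. Phys. 112 (1987), 471–490; Invent. Math. 97 (1989), 159–193.

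[Zw] M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
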